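# A Polynomial Kernel for Edge Multiway Cut

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Edge Multiway Cut, parameterized by the solution size $p$, has a deterministic kernel with $O(p^5)$ edges, for any number of terminals. More generally, every undirected graph whose terminals have total degree $k$ has an exact multicut-mimicking network with $O(k^5)$ edges, computable in deterministic polynomial time. The best previous bounds were $p^{O(\log p)}$ and $k^{O(\log k)}$.

## 1. Introduction

In **Edge Multiway Cut** we are given an undirected graph $G$, terminals $T\subseteq V(G)$ and an integer $p$. The question is whether deleting at most $p$ edges can separate all terminals from each other. A *polynomial kernel* is a polynomial-time reduction to an equivalent instance of size $p^{O(1)}$. Whether one exists is a long-standing open problem in kernelization [1, 2, 3].

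A closely related question concerns sparsification. Let $k=\sum_{t\in T}\deg(t)$ be the *capacity* of $(G,T)$. A *multicut-mimicking network* is a graph containing $T$ that has the same minimum multiway cut value as $G$ for every partition of $T$. Equivalently, it has the same minimum multicut value for every set of terminal pairs [2]. Wahlström [2] asked whether such networks of size $k^{O(1)}$ always exist.

### Previous results

- Kratsch and Wahlström [1] gave networks of size $O(k^{s+1})$ for partitions into at most $s$ parts, and kernels with $O(p^{s+1})$ vertices for $s$ terminals. Koana and Kumabe [4] derandomized their method.
- For arbitrary partitions, Wahlström [2] proved that size $k^{O(\log k)}$ suffices, and gave a randomized construction of size $k^{O(\log^3 k)}$. Anand, Lee, Li and Saranurak [5] improved the latter to $k^{O(\log^2 k)}$.
- Cho and Oh [6] preserved multicuts of value at most $c$ in hypergraphs of rank $r$ with $|T|c^{O(r\log c)}$ hyperedges.
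- In November 2026, Eiben, Sharma and Wahlström [3] gave deterministic networks of size $k^{O(\log k)}$ and kernels of size $p^{O(\log p)}$, also for vertex deletion. They note that even $k^{O(\sqrt{\log k})}$ is open for edge cuts.

### New results

**Theorem 1.** Given $(G,T)$ of capacity $k$, one can compute in deterministic polynomial time a multicut-mimicking network with at most $k+(37k)^5$ edges. It is obtained by contracting edges and deleting terminal-free components. For every partition of $T$, the surviving edges contain a minimum multiway cut of $G$.

**Theorem 2.** Edge Multiway Cut has a deterministic kernel with $O(p^5)$ vertices and edges.

Section 7 also gives consequences for Edge Multicut and Group Feedback Edge Set.

### Method and credit

We use the scheme of Cho and Oh [6], which goes back to [1, 2] and to Lovász's exterior algebra argument [7]. Non-essential edges are contracted one at a time. Each edge is represented by tensors, and an optimal cut through an essential edge certifies that its tensors are independent of those of all other edges.

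In those works each large side of the cut needs its own tensor factor. In [2, 6] the remaining sides are handled by a density argument, which causes the logarithm in the exponent.

We handle all sides with five factors, by giving each side its own direction in $\mathbb Q^5$. If the resulting certificate fails, we obtain a cheap labelling of the vertices by subspaces of $\mathbb Q^5$. We round this labelling to a multiway cut and contradict essentiality.

Three ingredients have precedents:

- One direction per terminal class is used in the reduction of Mader's path packing to linear matroid parity (see [8]).
- Our rounding uses min-wise hashing [9].
- Our Wronskian count is the subspace-design argument of Guruswami and Kopparty [10]. It was brought to matching by Chatterjee, Ghosh, Gurjar, Raj and Thierauf [11] and by Kopparty and Saraf [12], and to kernelization by Koana and Kumabe [4].

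The proofs of Theorems 1 and 2 use only textbook facts.

## 2. Definitions and the main proposition

Graphs may have parallel edges. Loops are deleted whenever they arise. For $Z\subseteq V$, let $E(Z)$ be the set of edges with both ends in $Z$, and $\partial Z$ the set with exactly one end in $Z$. Write $[s]=\{1,\dots,s\}$.

Let $\mathcal T=(T_1,\dots,T_s)$ be a partition of $T$. A *$\mathcal T$-colouring* is a map $\chi:V\to[s]$ that equals $i$ on $T_i$. Its *cut* $X(\chi)$ is the set of edges whose ends have different colours. The colouring is *optimal* if $|X(\chi)|$ is minimum. This minimum is the minimum multiway cut value of $\mathcal T$.

An edge is *inner* if neither end is a terminal. It is *essential* if, for some $\mathcal T$, every optimal $\mathcal T$-colouring cuts it.

**Proposition 3.** Suppose every component of $G$ contains a terminal. In deterministic polynomial time one can mark at most $(37k)^5$ inner edges so that every essential inner edge is marked.

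Sections 3–6 prove this proposition.

## 3. Rounding subspace labellings

Fix a partition $\mathcal T$ with $s$ parts. Let $B=\mathbb Q^5$ and
$$b_i=(1,i,i^2,i^3,i^4)\qquad(0\le i\le s).$$
Any five or fewer of these vectors are linearly independent. The vector $b_0$ corresponds to no colour.

For subspaces $L,L'\subseteq B$, define
$$\operatorname{dist}(L,L')=2\dim(L+L')-\dim L-\dim L'.$$
This is the sum of the codimensions of $L\cap L'$ in $L$ and in $L'$.

**Lemma 4.** Let $\chi$ be an optimal $\mathcal T$-colouring with cut $X$. Let $\Phi$ assign to each vertex $v$ a subspace $\Phi(v)\subseteq B$ containing $b_{\chi(v)}$, with $\Phi(t)=\langle b_{\chi(t)}\rangle$ for all $t\in T$. Put
$$\Delta=\sum_{xy\in E}\operatorname{dist}(\Phi(x),\Phi(y))-2|X|.$$

(a) At most $30\Delta$ edges of $X$ have an end $x$ with $b_0\in\Phi(x)$.

(b) If some edge $uv$ is cut by every optimal $\mathcal T$-colouring and $\Phi(u)\cap\Phi(v)\ne0$, then $\Delta\ge1$.

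**Proof.** Call a subspace $L\subseteq B$ a *label* if
$$S(L)=\{i\in[s]:b_i\in L\}$$
is nonempty. Call a label *special* if it contains $b_0$. A label $L\ne B$ has *type* $(\dim L,|S(L)|)$.

A label $L\ne B$ contains at most $\dim L$ of the vectors $b_0,\dots,b_s$. So $|S(L)|\le\dim L$, and the inequality is strict if $L$ is special.

Define $q(L)$ by the following table.

| $L$ | type (1,1) or (2,2) | type (2,1) or (3,3) | type (3,1) or (3,2) | dimension 4 | $B$ |
|---|---|---|---|---|---|
| $q(L)$ | 0 | 1/4 | 2/5 | 3/5 | 1 |

Choose $\xi\in[0,1)$ and a linear order on $[s]$, uniformly and independently. The same choices are used for all labels. Define
$$r(L)=\begin{cases}\text{the first element of }[s]&\text{if }\xi<q(L),\\ \text{the first element of }S(L)&\text{otherwise.}\end{cases}$$

Consider two labels $L,L'$, with values $q,q'$ and sets $S,S'$. Let $a=\Pr[r(L)=r(L')]$. The events $\xi<\min(q,q')$ and $\xi\ge\max(q,q')$ give
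$$a\ \ge\ \min(q,q')+\bigl(1-\max(q,q')\bigr)\frac{|S\cap S'|}{|S\cup S'|}.\tag{1}$$
Define the *slack* $\sigma(L,L')=\operatorname{dist}(L,L')-2(1-a)$.

**Claim.** The slack is nonnegative. It is at least $1/15$ if $L\ne L'$ and at least one of the two labels is special.

At distance $0$ the slack is $0$. At distance at least $3$ it is at least $1$. Two cases remain.

*Distance 1.* We may assume $L\subset L'$ with codimension one. Then $S\subseteq S'$ and $\sigma=2a-1$. Inequality (1) gives these lower bounds on $a$.

| $L$ | $L'$ of type $(j,j)$ for some $j\le 4$ | any other $L'$ |
|---|---|---|
| (1,1) | $\frac12$ | $\frac34$ |
| (2,2) | $\frac34\cdot\frac23=\frac12$ | $\frac35$ |
| (2,1) | $\frac14+\frac34\cdot\frac13=\frac12$ | $\frac14+\frac35\cdot\frac12=\frac{11}{20}$ |
| (3,3) | $\frac14+\frac25\cdot\frac34=\frac{11}{20}$ | $\frac14+\frac25=\frac{13}{20}$ |
| (3,1) or (3,2) | $\frac25+\frac25\cdot\frac14=\frac12$ | $\frac25+\frac25\cdot\frac13=\frac8{15}$ |
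| dimension 4 | does not occur | $\frac35$ |

All entries are at least $1/2$, so $\sigma\ge0$. If either label is special, then $L'$ is special and the last column applies. Then $a\ge8/15$, so $\sigma\ge1/15$.

*Distance 2.* Here $\sigma=2a\ge0$. Suppose $L$ is special, so that $\dim L\ge2$ and $q\ge1/4$. If $q'>0$, then $a\ge1/4$ by (1).

Otherwise $L'$ has type (1,1) or (2,2). Then $L'$ is not special, and $\dim L\le4$. We show that $S\cap S'\neq\emptyset$. This is clear if $L'\subset L$. If not, neither label contains the other, so $L\cap L'$ has codimension one in each. Both labels then have dimension 2. Thus $L=\langle b_0,b_i\rangle$ and $L'=\langle b_j,b_l\rangle$ intersect nontrivially, which forces $i\in\{j,l\}$.

Since $|S|\le3$ and $|S'|\le2$, we get $|S\cup S'|\le4$. By (1), $a\ge\frac25\cdot\frac14$, so $\sigma\ge1/5$. This proves the claim.

Now let $\chi'(v)=r(\Phi(v))$. Terminal labels have type (1,1), so $\chi'$ is always a $\mathcal T$-colouring. By linearity of expectation,
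$$\Delta=\sum_{xy\in E}\sigma(\Phi(x),\Phi(y))+2\,\mathbb E\bigl[\,|X(\chi')|-|X|\,\bigr].\tag{2}$$
Every slack is nonnegative, and $|X(\chi')|\ge|X|$ always holds by optimality.

*Proof of (a).* Let $H$ be the set of edges whose ends have different labels, at least one of them special. By (2) and the claim, $|H|\le15\Delta$.

For a special label $L$, the set $Z_L=\Phi^{-1}(L)$ contains no terminal. Recolouring all of $Z_L$ with one colour cannot improve $\chi$. Hence at most $|\partial Z_L|$ edges of $X$ have an end in $Z_L$. Summing over special labels bounds the number in (a) by
$$\sum_L|\partial Z_L|\le2|H|\le30\Delta.$$

*Proof of (b).* We show that $\chi'(u)=\chi'(v)$ with positive probability. If $q(\Phi(u))>0$, this happens whenever $\xi<q(\Phi(u))$ and $\chi(v)$ is first in the order. The case $q(\Phi(v))>0$ is symmetric.

Otherwise each of $\Phi(u),\Phi(v)$ is spanned by at most two of $b_1,\dots,b_s$. They intersect nontrivially, so they share some $b_i$. Then $\chi'(u)=\chi'(v)$ whenever $i$ is first in the order.

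So with positive probability $\chi'$ does not cut $uv$, and hence is not optimal. By (2), $\Delta>0$. Since $\Delta$ is an integer, $\Delta\ge1$. ∎

## 4. A Wronskian inequality

For $\alpha\in\mathbb Q$ and a positive integer $M$, let
$$\mathcal R(\alpha,M)=\operatorname{span}_{\mathbb Q}\{(z-\alpha)^{-j}:1\le j\le M\}\subseteq\mathbb Q(z).$$
By uniqueness of partial fractions, a sum of such spaces at distinct points is direct.

**Lemma 5.** Let $(\alpha_j)$ and $(\beta_g)$ be finitely many rationals, all distinct. Let $F_j\subseteq\mathcal R(\alpha_j,M_j)$ be subspaces, and put $F=\bigoplus_jF_j$ and $D=\dim F$. Suppose that for each $g$, the space $F$ has a subspace of dimension $c_g$ whose members all vanish to order at least $N$ at $\beta_g$. Then
$$N\sum_gc_g\ \le\ \sum_jM_j\dim F_j+D\Bigl(D+\sum_gc_g\Bigr).$$

**Proof.** The case $D=0$ is trivial. Otherwise take a basis $f_1,\dots,f_D$ of $F$, and form the Wronskian
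$$w=\det\bigl(f_i^{(l)}\bigr)_{1\le i\le D,\ 0\le l<D}.$$
In characteristic zero, linearly independent rational functions have a nonzero Wronskian. A change of basis multiplies $w$ by a nonzero constant, so we may choose a convenient basis at each point.

The only possible poles of $w$ are the $\alpha_j$. Take a union of bases of the spaces $F_j$. Only $\dim F_j$ rows have a pole at $\alpha_j$, each of order at most $M_j+D$. So the pole of $w$ there has order at most $(M_j+D)\dim F_j$.

At $\beta_g$, extend a basis of the given subspace to a basis of $F$. All entries are regular at $\beta_g$, and $c_g$ rows vanish to order at least $N-D$. So $w$ vanishes there to order at least $c_g(N-D)$.

All entries tend to $0$ at infinity, and hence so does $w$. Thus $w$ has no more finite zeros than poles, counted with multiplicity:
$$\sum_gc_g(N-D)\le\sum_j(M_j+D)\dim F_j.$$
Rearranging gives the lemma. ∎

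## 5. A subspace for each inner edge

Assume that every component of $G$ contains a terminal and that $m=|E|\ge1$. Then $k\ge1$. Let $U=V\setminus T$, and let $I$ be the set of inner edges. A spanning forest rooted at terminals shows that $|U|\le m$. Set
$$h=150m^2,\qquad d=37h.$$
Both of our applications of Lemma 5 have $D\le10m$ and $\sum_g c_g\le5m$. Its error term $D(D+\sum_g c_g)$ is therefore at most $h$.

### The construction

Choose integers $\alpha_v$ for $v\in U$, $\gamma_f$ for $f\in I$, and $\beta_g$ for $g\in E$, all distinct and in $[3m]$. Define
$$R_v=\mathcal R(\alpha_v,\ d\deg v),\qquad P_f=\mathcal R(\gamma_f,\ h),\qquad R=\bigoplus_{v\in U}R_v,\qquad P=\bigoplus_{f\in I}P_f.$$
For $(\varphi,\psi)\in R\oplus P$ and a vertex $x$, put
$$\rho_x=\varphi_x+\sum_{f\in I:\ x\in f}\psi_f,\tag{3}$$
where $\varphi_x=0$ for $x\in T$. In particular, $\rho_x=0$ at terminals.

Let $J=\bigoplus_{g\in E}\mathbb Q^{2d}$. Define a linear map $A:R\oplus P\to J$ whose component at the edge $g=xy$ lists the first $2d$ Taylor coefficients of $\rho_x+\rho_y$ at $\beta_g$. Finally, let
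$$Q=J/A(R),$$
let $\omega:P\to Q$ be the map induced by $A$, and put
$$W_f=\omega(P_f)\qquad(f\in I).$$
None of these objects depends on a partition of $T$.

**Lemma 6.** $\dim Q=dk$.

**Proof.** We have $\dim J=2dm$ and $\dim R=d(2m-k)$. So it suffices to show that $A$ is injective on $R$.

Suppose $A(\varphi,0)=0$ and $Z=\{v\in U:\varphi_v\ne0\}$ is nonempty. Take $F_v=\langle\varphi_v\rangle$ for $v\in Z$. For each edge $g=xy$ with an end in $Z$, the function $\varphi_x+\varphi_y$ is nonzero and vanishes to order at least $2d$ at $\beta_g$. Lemma 5 gives
$$2d\bigl(|E(Z)|+|\partial Z|\bigr)\le d\bigl(2|E(Z)|+|\partial Z|\bigr)+h.$$
Hence $d|\partial Z|\le h<d$, so $\partial Z=\emptyset$. This is impossible, since $Z$ contains no terminal and every component contains one. ∎

### The certificate of an essential edge

Let $e=uv$ be an essential inner edge. Fix a partition $\mathcal T$ whose optimal colourings all cut $e$, and an optimal $\mathcal T$-colouring $\chi$ with cut $X$. Use the vectors $b_i\in B$ of Section 3.

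For $f\in I\setminus\{e\}$, let $\kappa(f)=0$ if $f\in X$. Otherwise let $\kappa(f)$ be the common colour of the ends of $f$. Define
$$K=\sum_{f\in I\setminus\{e\}}W_f\otimes b_{\kappa(f)}\ \subseteq\ Q\otimes B.$$

**Lemma 7.** $\dim W_e=h$ and $(W_e\otimes B)\cap K=0$.

**Proof.** Both assertions follow if no nonzero $\psi_e\in P_e\otimes B$ satisfies $(\omega\otimes\mathrm{id})(\psi_e)\in K$. Suppose such a $\psi_e$ exists.

We view elements of $\mathbb Q(z)\otimes B$ as $B$-valued rational functions. By the definitions of $K$ and $Q$, there are
$$\psi_f\in P_f\otimes b_{\kappa(f)}\quad(f\in I\setminus\{e\}),\qquad\varphi_x\in R_x\otimes B\quad(x\in U)$$
with $(A\otimes\mathrm{id})(\varphi,\psi)=0$. Define $\rho_x$ by (3). Then for every edge $g=xy$,
$$\rho_x+\rho_y\ \text{ vanishes to order at least }2d\text{ at }\beta_g.\tag{4}$$

*Step 1: a labelling.* For a $B$-valued function $\eta$, let $[\eta]\subseteq B$ be the span of its partial fraction coefficients. For $\lambda\in B^*$, the scalar function $\lambda\eta$ is zero exactly when $\lambda$ annihilates $[\eta]$. Put
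$$\Phi(x)=\langle b_{\chi(x)}\rangle+[\varphi_x]+\sum_{f\in I:\ x\in f}[\psi_f].$$
This labelling satisfies the hypotheses of Lemma 4. Let $\Delta$ be as in that lemma, and let
$$Y=\{f\in(I\cap X)\setminus\{e\}:\psi_f\ne0\}.$$
The labels at the ends of an edge of $Y$ contain $b_0$. Also, $\Phi(u)\cap\Phi(v)\supseteq[\psi_e]\ne0$. Lemma 4 therefore gives
$$|Y|\le30\Delta,\qquad\Delta\ge1.\tag{5}$$

*Step 2: a space of scalar functions.* Define
$$F_x=\{\lambda\varphi_x:\lambda\in B^*,\ \lambda(b_{\chi(x)})=0\}\subseteq R_x\qquad(x\in U),$$
$$F_f=\{\lambda\psi_f:\lambda\in B^*\}\subseteq P_f\qquad(f\in I\cap X).$$
The function $\lambda\varphi_x$ depends only on the restriction of $\lambda$ to $\Phi(x)$, so $\dim F_x\le\dim\Phi(x)-1$. Moreover, $\dim F_e\le5$, $\dim F_f=1$ for $f\in Y$, and all other $F_f$ are zero.

Let $F$ be the direct sum of all these spaces. Its dimension is at most $4m+5+m\le10m$.

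*Step 3: zeros.* Fix an edge $g=xy$, and let $B_g=\langle b_{\chi(x)},b_{\chi(y)}\rangle$. For $\lambda\in B^*$ annihilating $B_g$, consider
$$\lambda(\rho_x+\rho_y)=\lambda\varphi_x+\lambda\varphi_y+\sum_fn_f\,\lambda\psi_f.\tag{6}$$
The sum is over the inner edges $f$ meeting $\{x,y\}$, and $n_f\in\{1,2\}$ is the number of ends of $f$ in $\{x,y\}$.

If such an $f$ is not in $X$, then $\kappa(f)\in\{\chi(x),\chi(y)\}$, so $\lambda\psi_f=0$. All other terms of (6) lie in $F$ by definition. Thus (6) belongs to $F$.

The terms of (6) belong to spaces with distinct poles. So (6) is zero exactly when each term is zero, that is, exactly when $\lambda$ annihilates $\Phi(x)+\Phi(y)$. The functions (6) therefore form a subspace of $F$ of dimension
$$c_g=\dim(\Phi(x)+\Phi(y))-\dim B_g.$$
By (4), they all vanish to order at least $2d$ at $\beta_g$.

*Step 4: counting.* Lemma 5 gives
$$2d\sum_{g\in E}c_g\ \le\ d\sum_{x\in V}\deg(x)\bigl(\dim\Phi(x)-1\bigr)+h(5+|Y|)+h,\tag{7}$$
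where terminals contribute zero to the sum over $V$. That sum equals
$$\sum_{xy\in E}\bigl(\dim\Phi(x)+\dim\Phi(y)-2\bigr).$$
We have $\dim B_g=2$ for $g\in X$, and $\dim B_g=1$ otherwise. So for every edge $g=xy$,
$$2c_g-\bigl(\dim\Phi(x)+\dim\Phi(y)-2\bigr)=\operatorname{dist}(\Phi(x),\Phi(y))-2\cdot\mathbf 1_{g\in X}.$$
Hence (7) says that $d\Delta\le h(6+|Y|)$. Using $d=37h$ and (5), we get
$$37\Delta\le6+30\Delta\le36\Delta,$$
which contradicts $\Delta\ge1$. ∎

## 6. Proof of Proposition 3

If $G$ has no edges, there is nothing to mark. Otherwise use the construction of Section 5. For a subspace $W\subseteq Q$, let
$$\operatorname{Sym}(W)=\operatorname{span}\{w^{\otimes5}:w\in W\}\subseteq Q^{\otimes5}.$$
In characteristic zero, this is the space of symmetric tensors in $W^{\otimes5}$. It has dimension $\binom{\dim W+4}{5}$.

**Marking rule.** Mark $e\in I$ if $\dim W_e=h$ and
$$\operatorname{Sym}(W_e)\cap\sum_{f\in I\setminus\{e\}}\operatorname{Sym}(W_f)=0.\tag{8}$$

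**Few edges are marked.** By (8), the spaces $\operatorname{Sym}(W_e)$ of the marked edges form a direct sum inside $\operatorname{Sym}(Q)$. By Lemma 6, their number is at most
$$\binom{dk+4}{5}\Big/\binom{h+4}{5}=\prod_{j=0}^4\frac{dk+j}{h+j}\le\Bigl(\frac{dk}{h}\Bigr)^5=(37k)^5.$$

**Every essential inner edge is marked.** Let $e$ be such an edge, and take $K$ as in Lemma 7. That lemma gives $\dim W_e=h$.

Let $\pi:Q\otimes B\to(Q\otimes B)/K$ be the quotient map, and let $\varepsilon_1,\dots,\varepsilon_5$ be the standard basis of $B$. Define a linear map
$$\Theta:Q^{\otimes5}\to{\textstyle\bigwedge^5}\bigl((Q\otimes B)/K\bigr),\qquad
x_1\otimes\dots\otimes x_5\mapsto\pi(x_1\otimes\varepsilon_1)\wedge\dots\wedge\pi(x_5\otimes\varepsilon_5).$$

Let $w\in W_f$ with $f\ne e$. Then $\pi(w\otimes b_{\kappa(f)})=0$ is a nontrivial linear relation among the five vectors $\pi(w\otimes\varepsilon_j)$. Hence $\Theta(w^{\otimes5})=0$. So $\Theta$ vanishes on the sum in (8).

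Now let $w_1,\dots,w_h$ be a basis of $W_e$. By Lemma 7, the $5h$ vectors $\pi(w_i\otimes\varepsilon_j)$ are linearly independent. The map $\Theta$ sends the basis tensors $w_{i_1}\otimes\dots\otimes w_{i_5}$ to wedge products of distinct five-element subsets of these vectors. So $\Theta$ is injective on $W_e^{\otimes5}$, and (8) follows.

**Running time.** The $l$-th Taylor coefficient of $(z-\alpha)^{-j}$ at $\beta$ is
$$(-1)^l\binom{j+l-1}{l}(\beta-\alpha)^{-j-l}.$$
Here $j,l,\alpha,\beta$ are polynomially bounded in $m$. So $A$ is an explicit rational matrix of polynomial bit size.

Since $k\le2m$, the space $Q^{\otimes5}$ has dimension $(dk)^5=m^{O(1)}$. A basis of $\operatorname{Sym}(W_f)$ is obtained by symmetrizing products of basis vectors of $W_f$. Condition (8) is then a comparison of ranks. Gaussian elimination over $\mathbb Q$ computes the quotient, the bases and the ranks in deterministic polynomial time. ∎

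## 7. Networks and kernels

### Proof of Theorem 1

Delete all terminal-free components and apply Proposition 3. If some inner edge $e$ is unmarked, contract that edge, recompute the marking, and repeat.

Colourings of $G/e$ correspond to the colourings of $G$ that do not cut $e$, and corresponding colourings have the same cut. An unmarked edge is not essential. So each contraction preserves the optimum for every partition. It also preserves all terminal degrees, and every component still contains a terminal.

The process stops after at most $|E|$ contractions. At most $(37k)^5$ inner edges remain, together with at most $k$ edges incident to terminals. An optimal colouring of the final graph lifts to an optimal colouring of $G$ that cuts only surviving edges. ∎

### Proof of Theorem 2

We first bound the capacity by the isolating-cut reduction of Dahlhaus et al. [13]. Call a vertex set *$t$-isolating* if it contains $t$ and no other terminal. For each terminal $t$ in turn, use maximum flow to find a $t$-isolating set $Z$ that minimizes $|\partial Z|$ in the current graph. Merge $Z$ into $t$.

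This step preserves the optimum. To see this, let $C$ be the colour class of $t$ in an optimal colouring for the partition of $T$ into singletons. The set $C\cap Z$ is $t$-isolating, so submodularity gives
$$|\partial(C\cup Z)|\le|\partial C|+|\partial Z|-|\partial(C\cap Z)|\le|\partial C|.$$
Giving all of $Z$ the colour of $t$ creates no new cut edge with both ends outside $C\cup Z$. The recoloured solution is therefore still optimal.

After $t$ is processed, $\deg(t)\le|\partial Z'|$ for every $t$-isolating set $Z'$. Later merges preserve this, since they leave $\deg(t)$ unchanged and only restrict the available cuts. Applying the inequality to the colour classes of an optimal colouring of the final graph gives $k\le2\,\mathrm{opt}$.

If $k>2p$, output a fixed no-instance. Otherwise apply Theorem 1 and delete isolated vertices. The result is an equivalent instance with at most $2p+(74p)^5$ edges. If a simple graph is required, subdivide every edge, which does not change the optimum. ∎

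### Two further consequences

In **Edge Multicut**, we must separate $\ell$ given vertex pairs by deleting at most $p$ edges.

**Corollary 8.** Edge Multicut has a deterministic kernel with $O(\ell^5p^5)$ edges.

**Proof.** Join each vertex that occurs in a pair to its own new terminal by $p+1$ parallel edges, and move the pairs to the new terminals. For budget $p$ this is an equivalent instance. Its capacity is at most $2\ell(p+1)$. Its optimum is the least multiway cut value over the terminal partitions that separate all $\ell$ pairs. Theorem 1 preserves all these values. ∎

In **Group Feedback Edge Set**, each edge has an orientation $(x,y)$ and a label $g_{xy}$ in a finite group $\Gamma$, given by its multiplication table. We seek an assignment $a:V\to\Gamma$ that violates at most $p$ of the constraints $a(y)=a(x)g_{xy}$.

**Corollary 9.** Given an instance and an assignment that violates $\ell$ constraints, one can compute in deterministic polynomial time an instance over $\Gamma$ with the same optimum and $O(\ell^5)$ edges. The bound does not depend on $\Gamma$.

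**Proof.** We follow the reduction of [1, 2]. Let $a_0$ be the given assignment. Replace each label $g_{xy}$ by $a_0(x)g_{xy}a_0(y)^{-1}$. This preserves the optimum and leaves exactly $\ell$ non-identity labels.

Replace each non-identity edge by a path of three edges, with the label on the middle edge and the identity on the other two. This also preserves the optimum. Let $T$ be the set of $2\ell$ new vertices, and let $H$ be the graph of identity edges. Then $(H,T)$ has capacity $2\ell$.

Fix an assignment on $T$. The least number of violated edges of $H$, over all extensions, is the multiway cut value of the partition of $T$ by assigned value. So we may replace $H$ by the network of Theorem 1. ∎

Group Feedback Edge Set has a polynomial-time $O(\log\mathrm{opt})$-approximation [14]. Combined with Corollary 9, it reduces every instance to $O(p^5\log^5p)$ edges, independently of the group.

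## 8. What remains open

We do not settle Vertex Multiway Cut, for which the bound $p^{O(\log p)}$ of [3] remains the best known. Lemma 4 relies on each cut edge meeting exactly two colour classes, whereas a deleted vertex can meet many. We also do not claim that the exponent 5 is optimal.
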